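# A polynomial-time approximation scheme for Nash equilibria in normal-form games with boundedly many actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A normal-form game with $n$ players and $m$ actions each has $N=nm^n$ payoff entries. For fixed $m$ and $\varepsilon$, the best known deterministic algorithm finds an $\varepsilon$-Nash equilibrium in time $N^{O(\log\log\log N)}$, even when $m=2$. We give a deterministic algorithm with running time $N^{O(\log(1/\varepsilon))}$, which is a PTAS. We also give a zero-error randomized algorithm that lowers the exponent to $O(\log\log(1/\varepsilon))$. Both algorithms discretize strategy space and payoff space together, an idea that Ortiz and Irfan used for games on trees.

## 1. Introduction

A game has $n$ players, $m\ge2$ actions per player, and explicitly listed rational payoffs in $[0,1]$. Let $N=nm^n$, and let $B\ge N$ be the bit length of the input. A mixed profile is an *$\varepsilon$-equilibrium* if no player can gain more than $\varepsilon$ by deviating. Throughout, $0<\varepsilon\le1/4$ and logarithms are binary.

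If $m$ is unbounded, there is no PTAS even for two players, assuming the Exponential Time Hypothesis for PPAD [Ru]. We settle the complementary case, where $m$ is fixed and $n$ is unbounded.

### Previous results

The bounds below are for fixed $m$ and omit factors polynomial in $B$.

- Improving on Lipton, Markakis and Mehta [LMM], Babichenko, Barman and Peretz [BP, BBP] showed that some $\varepsilon$-equilibrium uses only multiples of $1/k$, where $k=O(\varepsilon^{-2}\log(n/\varepsilon))$. Exhaustive search then takes time $N^{O(\log\log\log N+\log(1/\varepsilon))}$.
- Real algebraic methods [LM] take time $N^{O(\log\log N)}\operatorname{polylog}(1/\varepsilon)$.
- Babichenko and Peretz [BP] asked whether $k$ can be independent of $n$, noting that this would give a polynomial-time algorithm for two-action games. Arieli and Babichenko [AB] obtained polynomial time for *weak* equilibria, in which a constant fraction of the players may have arbitrary regret. They left the standard notion open.
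- For some constant $\varepsilon$, $N^{\Omega(1)}$ payoff queries are necessary even when $m=2$ [Ru].

Attias, Dagan, Daskalakis, Yao and Zampetakis [ADDYZ] analyse path following and recursive candidate search on *randomly perturbed* instances. A revision of their paper also treats normal-form games, but I was unable to consult the statement of that result. A smoothed bound of the form $(1/\sigma)^{O(n)}$, for noise level $\sigma$, would give a randomized $N^{O(\log(1/\varepsilon))}$ algorithm. I therefore claim no novelty for that randomized bound. The contributions here are determinism and the doubly logarithmic exponent, both on worst-case inputs.

### New results

**Theorem 1.** A deterministic algorithm computes an $\varepsilon$-equilibrium in time $(\log(2m)/\varepsilon)^{O(nm)}\operatorname{poly}(B)$. For fixed $m$ this is $N^{O(\log(1/\varepsilon))}\operatorname{poly}(B)$.

**Theorem 2.** A randomized algorithm always outputs an $\varepsilon$-equilibrium and has expected running time $(\log(m/\varepsilon))^{O(nm)}\operatorname{poly}(B,1/\varepsilon)$. For fixed $m$ this is $N^{O(\log\log(1/\varepsilon))}\operatorname{poly}(B,1/\varepsilon)$.

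Thus, for fixed $m$ and small fixed $\varepsilon$, the complexity is $N^{\Theta(1)}$. At $\varepsilon=1/n$, the earlier upper bounds listed above all have exponent $O(\log\log N)$, while Theorem 2 has exponent $O(\log\log\log N)$.

### The idea

Ortiz and Irfan [OI] put a grid on payoffs as well as on strategies, and tabulate the strategies that are consistent with given payoff values. Their tables are small because the game is a tree.

A general game has no such structure, but an approximate equilibrium leaves us free to choose a small shift of the payoffs. We refine the two grids together. At each step we choose a payoff cell that is consistent with few strategy grid points, and Brouwer's theorem guarantees that at least one remains. The main difficulty is to make this choice deterministically without losing a factor $2^{\Theta(n)}$ at every refinement. For Theorem 2 we instead pick a random point of the payoff grid and follow a path through the strategy cells consistent with it.

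## 2. From games to multilinear charts

We write $\|\cdot\|$ for the Euclidean norm of a vector and the Frobenius norm of a matrix. For a set $S$ of coordinates, put $\partial_S=\prod_{j\in S}\partial_j$ and $\Delta^S=\prod_{j\in S}\Delta_j$.

A multilinear map $P$ satisfies $P(x+\Delta)=\sum_S\partial_SP(x)\Delta^S$. If $\Delta$ has independent mean-zero coordinates, the monomials $\Delta^S$ are orthogonal. Hence
$$\mathbb E\|P(x+\Delta)\|^2=\sum_S\|\partial_SP(x)\|^2\prod_{j\in S}\mathbb E\Delta_j^2. \tag{1}$$

Arrange each player's actions as the leaves of a binary tree with $m-1$ internal nodes and depth $\lceil\log m\rceil$. There are $d=n(m-1)$ internal nodes in all. A point $p\in[0,1]^d$ defines a mixed profile: each player walks down her tree, going right at node $v$ with probability $p_v$.

Let $V_v(p)$ be the expected payoff of the owner of $v$ when she starts her walk at $v$ and the others follow $p$. For internal $v$, put
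$$f_v=V_{\mathrm{right}(v)}-V_{\mathrm{left}(v)}.$$
The map $f:[0,1]^d\to[-1,1]^d$ is multilinear. It can be evaluated in polynomial time, and all its coefficients can be computed in time $2^{O(d)}\operatorname{poly}(B)$.

Let $\eta=16^{-\ell_0}$, where $\ell_0\ge3$ is the least integer with $2\eta\lceil\log m\rceil\le\varepsilon$. Let $\pi$ clip each coordinate to $[\eta,1-\eta]$. We use the *normal map* (cf. [Ro])
$$F(z)=z-\pi(z)-f(\pi(z)).$$
We call its target space *payoff space*, and set $Y_*=[0,\eta]^d$.

**Lemma 3.**
(a) If $\|F(z)\|_\infty\le2\eta$, then $\pi(z)$ defines an $\varepsilon$-equilibrium.
(b) Every $y\in Y_*$ equals $F(z)$ for some $z\in[-4,4]^d$.

*Proof.* (a) Let $p=\pi(z)$. If $f_v(p)>2\eta$, then $z_v>p_v$, so $p_v=1-\eta$. In all cases, therefore, $(1-p_v)f_v(p)\le2\eta$. Symmetrically, $-p_vf_v(p)\le2\eta$. These two quantities are $V_{\mathrm{right}(v)}-V_v$ and $V_{\mathrm{left}(v)}-V_v$. Summing along a path from the root to a leaf shows that no pure deviation gains more than $2\eta\lceil\log m\rceil$.

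(b) Apply Brouwer's theorem to $z\mapsto y+\pi(z)+f(\pi(z))$ on $[-4,4]^d$. ∎

Partition $[-4,4]$ into intervals as follows.

- Cut each interval $[2^{-j-1},2^{-j}]\subseteq[\eta,1/2]$ into 8 equal parts.
- Reflect these parts about $1/2$.
- Cut each of $[-4,\eta]$ and $[1-\eta,4]$ into 64 equal parts.

This gives $M=O(\log(1/\eta))$ intervals. Their lengths lie in $[\eta/8,1/8]$, and their endpoints are multiples of $\eta/64$. Each of the $M^d$ product boxes $\prod_j[a_j,a_j+r_j]$ defines a *chart*
$$G(x)=F(a_1+r_1x_1,\dots,a_d+r_dx_d),\qquad x\in[0,1]^d.$$
A chart is multilinear. We extend it to $\mathbb R^d$ as a polynomial.

**Lemma 4.** For every chart $G$ and every $x\in[0,1]^d$,
$$\sum_{S\ne\emptyset}8^{|S|}\|\partial_SG(x)\|^2\le d. \tag{2}$$

*Proof.* Let $z$ correspond to $x$, and let $p=\pi(z)$. Apply (1) to $f_v$ with $p+\Delta$ a vector of independent Bernoulli variables. This gives
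$$\sum_S(\partial_Sf_v(p))^2\prod_{j\in S}p_j(1-p_j)\le1.$$
For each $j$, either $\pi_j$ is constant on the box, or $r_j^2\le p_j(1-p_j)/64$. So the weighted sum in (2), formed for the function $x\mapsto f_v(\pi(z))$, is at most $1/8$.

The function $z_v-\pi_v(z)$ is affine in $x_v$ with slope at most $1/8$, so its weighted sum is also at most $1/8$. By the triangle inequality, each coordinate $G_v$ contributes at most $1/2$ to (2). ∎

**Random rounding.** Let $1/h$ be a positive integer. For $q\in h\mathbb Z^d$, put
$$w_h(x,q)=\prod_j\max(0,\,1-|x_j-q_j|/h).$$
The *$h$-rounding* of $x$ is the random grid point with law $w_h(x,\cdot)$. It has independent coordinates and mean $x$, and it moves each coordinate by at most $h$. It lies in $[0,1]^d$ whenever $x$ does. For such $x$, (1) and (2) give $\mathbb E\|G(q)-G(x)\|^2\le h^2d/8$. By Markov's inequality,
$$\Pr\big[\|G(q)-G(x)\|\le h\sqrt d/2\big]\ge1/2. \tag{3}$$

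If $h'=h/16$, then $w_h(\cdot,q)$ is multilinear on each cell of the $h'$-grid. Consequently
$$w_h(x,q)=\sum_{q'\in h'\mathbb Z^d}w_{h'}(x,q')\,w_h(q',q). \tag{4}$$

## 3. The deterministic algorithm

### 3.1 Tables

For $\ell\ge\ell_0$, put
$$t_\ell=2^{-\ell},\qquad h_\ell=t_\ell^4,\qquad \mu_\ell=t_\ell^5,\qquad \sigma_\ell=t_\ell^6.$$
Thus $h_{\ell_0}=\eta$ and $\sigma_\ell^2=h_\ell^3$. Let $L\ge\ell_0$ be least with $h_L\sqrt d\le\eta$. The number of levels is $K=L-\ell_0+1=O(\log 2d)$.

For an axis-parallel cube $Y\subseteq Y_*$, define the *table*
$$\mathcal T_\ell(Y)=\{(G,q):\ G\text{ a chart},\ q\in h_\ell\mathbb Z^d\cap[0,1]^d,\ \operatorname{dist}(G(q),Y)\le h_\ell\sqrt d\}.$$
Inequality (3) gives the following property.

**(R)** If $x\in[0,1]^d$ and $\operatorname{dist}(G(x),Y)\le h_\ell\sqrt d/2$, then the $h_\ell$-rounding $q$ of $x$ satisfies $(G,q)\in\mathcal T_\ell(Y)$ with probability at least $1/2$.

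This has two consequences. First, every table is nonempty, by Lemma 3(b). Second, if $Y'\subseteq Y$, then each entry of $\mathcal T_{\ell+1}(Y')$ is within $\ell_\infty$-distance $h_\ell$ of an entry of $\mathcal T_\ell(Y)$ with the same chart. So the finer table can be built by testing at most $33^d|\mathcal T_\ell(Y)|$ candidates.

The algorithm uses a potential $\Phi_\ell$, defined in §3.2.

**Algorithm.** Set $Y_{\ell_0}=Y_*$ and build $\mathcal T_{\ell_0}(Y_*)$ by enumeration. For $\ell=\ell_0,\dots,L-1$:

1. Move every face of $Y_\ell$ inward by $\mu_\ell$, obtaining a cube $Y_\ell^-$.
2. Cut $Y_\ell^-$ into $16^d$ equal cubes, called the *children* of $Y_\ell$, and build their tables at level $\ell+1$.
3. Let $Y_{\ell+1}$ be a child whose potential $\Phi_{\ell+1}$ is at most twice the minimum over the children.

Finally, take any entry of $\mathcal T_L(Y_L)$, let $z$ be the corresponding point, and output $\pi(z)$.

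If $b_\ell$ is the side length of $Y_\ell$, then $b_{\ell+1}/h_{\ell+1}=b_\ell/h_\ell-2t_\ell$. Since $\sum_{\ell\ge\ell_0}t_\ell\le1/4$, we have
$$h_\ell/2\le b_\ell\le h_\ell. \tag{5}$$

The output is correct by Lemma 3(a), because $\|F(z)\|_\infty\le\eta+h_L\sqrt d\le2\eta$. It remains to define a computable potential that keeps the tables small.

### 3.2 The potential

The potential is a pessimistic estimator in the sense of Raghavan [Ra]. It uses tangent maps to anticipate the sizes of all later tables.

Fix a chart $G$. Write $\partial_uG=DG\cdot u$, and let
$$A_q(x)=G(q)+DG(q)(x-q)$$
be the tangent map at $q$. Put $\lambda_\ell=1+\sum_{j=\ell_0}^{\ell-1}h_j^2\in[1,2]$, and define
$$R_\ell(q,u)=\sum_T\lambda_\ell^{|T|}\|\partial_T\partial_uG(q)\|^2=\mathbb E_\xi\|\partial_uG(q+\xi)\|^2. \tag{6}$$
Here $\xi$ is uniform on $\{\pm\sqrt{\lambda_\ell}\}^d$, and the second equality is (1). For $q\in[0,1]^d$, this is a positive semidefinite quadratic form in $u$. By (2), its trace is
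$$\sum_{S\ne\emptyset}|S|\lambda_\ell^{|S|-1}\|\partial_SG(q)\|^2\le d. \tag{7}$$

Let $g,g'$ be standard Gaussian vectors in $\mathbb R^d$, and let $a$ be uniform on $\{\ell_0,\dots,L\}$, all independent. Put $\zeta=h_ag'$. The law of $\zeta$ is the same at every level. Define
$$\kappa_\ell(v,Y)=\Pr[v+\zeta+\sigma_\ell g\in Y],$$
$$W_\ell(G,q;Y)=\int_{\mathbb R^d}w_{h_\ell}(x,q)\,\kappa_\ell(A_q(x),Y)\,e^{-R_\ell(q,x-q)/h_\ell}\,dx,$$
$$\Phi_\ell(Y)=\frac1{\operatorname{vol}Y}\sum_{(G,q)\in\mathcal T_\ell(Y)}W_\ell(G,q;Y).$$
The exponential factor discounts directions in which the tangent map is unreliable.

In the next four lemmas, $t,h,\mu,\sigma$ refer to level $\ell$, and $h',\sigma'$ refer to level $\ell+1$.

**Lemma 5 (the potential bounds the table).** If $Y$ has side at most $h$, then $|\mathcal T_\ell(Y)|\le Ke^{5d}\,\Phi_\ell(Y)$.

*Proof.* Fix an entry $(G,q)$. Let $y$ be uniform in $Y$, and independently let $x$ have density $h^{-d}w_h(x,q)$. Then $u=x-q$ has independent mean-zero coordinates of variance at most $h^2$.

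With probability $1/K$ we have $a=\ell$. In that case $\zeta+\sigma g$ is Gaussian with coordinate variance in $[h^2,2h^2]$. Hence
$$\frac{W_\ell(G,q;Y)}{\operatorname{vol}Y}\ge\frac{(4\pi)^{-d/2}}K\,\mathbb E\exp\Big(-\frac{\|y-A_q(x)\|^2}{2h^2}-\frac{R_\ell(q,u)}h\Big).$$
We have $\|y-G(q)\|\le2h\sqrt d$ and $\|DG(q)\|^2\le d$, so $\mathbb E\|y-A_q(x)\|^2\le5h^2d$. By (7), $\mathbb ER_\ell(q,u)/h\le d$.

By Jensen's inequality, each entry contributes at least $K^{-1}(4\pi)^{-d/2}e^{-7d/2}\ge K^{-1}e^{-5d}$ to $\Phi_\ell(Y)$. ∎

**Lemma 6 (changing the tangent point).** Fix a chart, $q'\in[0,1]^d$ and $x\in\mathbb R^d$. Let $q$ be the $h$-rounding of $q'$. Put
$$Z=\frac{\|A_q(x)-A_{q'}(x)\|^2}{\sigma^2}+\frac{R_\ell(q,x-q)}h,\qquad R'=R_{\ell+1}(q',x-q').$$
Then $\mathbb EZ\le4R'/h+4hd$.

*Proof.* Write $u=x-q'$, $\Delta=q-q'$ and $c_S=\partial_SG(q')$. Expanding about $q'$ gives
$$A_q(x)-A_{q'}(x)=\sum_{|S|\ge2}(1-|S|)c_S\Delta^S+\big(\partial_uG(q)-\partial_uG(q')\big).$$
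By orthogonality and (2), the first term has second moment at most $h^4d$. By (1) and $\lambda_{\ell+1}\ge1$, the second has second moment at most $h^2R'$. Since $\sigma^2=h^3$, the first summand of $Z$ has expectation at most $2hd+2R'/h$.

For the second summand, use
$$R_\ell(q,u-\Delta)\le2R_\ell(q,u)+2R_\ell(q,\Delta).$$
Take $\xi$ in (6) independent of $\Delta$. Each $\Delta_j+\xi_j$ has variance at most $\lambda_\ell+h^2=\lambda_{\ell+1}$. So (1) and (6) give $\mathbb ER_\ell(q,u)\le R'$. Also,
$$\mathbb ER_\ell(q,\Delta)=\mathbb E\Big\|\sum_{S\neq\emptyset}c_S\sum_{j\in S}\Delta_j(\Delta+\xi)^{S\setminus\{j\}}\Big\|^2.$$
The inner sums for distinct sets $S$ are orthogonal, because a coordinate belonging to just one of the two sets contributes an independent mean-zero factor to every product. The inner sum for $S$ has second moment at most $|S|^2h^22^{|S|-1}\le h^28^{|S|}$. Thus $\mathbb ER_\ell(q,\Delta)\le h^2d$ by (2).

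The second summand of $Z$ therefore also has expectation at most $2R'/h+2hd$. ∎

**Lemma 7 (summable loss).** Some child $Y'$ of $Y=Y_\ell$ satisfies $\Phi_{\ell+1}(Y')\le2e^{10td}\,\Phi_\ell(Y)$.

*Proof.* We first show that, for all $v,v'\in\mathbb R^d$,
$$\kappa_\ell(v,Y)\ge(1-t^2)^d\,e^{-\|v-v'\|^2/\sigma^2}\,\kappa_{\ell+1}(v',Y^-). \tag{8}$$
Let $s^2=\sigma^2-\sigma'^2\in[\sigma^2/2,\sigma^2]$, and let $g''$ be a new independent standard Gaussian vector. Then $v+\zeta+\sigma g$ has the law of
$$(v'+\zeta+\sigma'g)+(v-v'+sg'').$$
The two brackets are independent. Their sum lies in $Y$ if the first lies in $Y^-$ and the second lies in $C=[-\mu,\mu]^d$. Pairing opposite points of $C$ in the Gaussian integral and using $\cosh\ge1$ gives
$$\Pr[v-v'+sg''\in C]\ge e^{-\|v-v'\|^2/(2s^2)}\Pr[sg''\in C].$$
Chebyshev's inequality gives $\Pr[sg''\in C]\ge(1-\sigma^2/\mu^2)^d=(1-t^2)^d$. This proves (8).

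Now fix $(G,q')\in\mathcal T_{\ell+1}(Y^-)$ and $x\in\mathbb R^d$, and use the notation of Lemma 6. By (R), the event $\mathcal E=\{(G,q)\in\mathcal T_\ell(Y)\}$ has probability at least $1/2$. Since $Z\ge0$ and $h'=h/16$,
$$\mathbb E[Z\mid\mathcal E]\le8R'/h+8hd\le R'/h'+8hd.$$
By Jensen's inequality, $\mathbb E[\mathbf 1_{\mathcal E}\,e^{-Z}]\ge\frac12e^{-R'/h'-8hd}$. Apply (8) with $v=A_q(x)$ and $v'=A_{q'}(x)$. With $\theta=\frac12(1-t^2)^de^{-8hd}$, we obtain
$$\sum_{q:\,(G,q)\in\mathcal T_\ell(Y)}w_h(q',q)\,\kappa_\ell(A_q(x),Y)\,e^{-R_\ell(q,x-q)/h}\ \ge\ \theta\,\kappa_{\ell+1}(A_{q'}(x),Y^-)\,e^{-R'/h'}.$$

Multiply by $w_{h'}(x,q')$, sum over $(G,q')\in\mathcal T_{\ell+1}(Y^-)$, and integrate over $x$. By (4), the left side becomes at most $\operatorname{vol}(Y)\Phi_\ell(Y)$. Therefore
$$\operatorname{vol}(Y)\Phi_\ell(Y)\ \ge\ \theta\sum_{(G,q')\in\mathcal T_{\ell+1}(Y^-)}W_{\ell+1}(G,q';Y^-)\ \ge\ \theta\sum_{\text{children }Y'}\operatorname{vol}(Y')\Phi_{\ell+1}(Y').$$
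The last step holds because $W_{\ell+1}$ is additive in its cube argument and $\mathcal T_{\ell+1}(Y')\subseteq\mathcal T_{\ell+1}(Y^-)$.

By (5), the children have total volume at least $(1-4t)^d\operatorname{vol}Y$. So some child has potential at most $\theta^{-1}(1-4t)^{-d}\Phi_\ell(Y)$. Since $t\le1/8$,
$$\theta^{-1}(1-4t)^{-d}\le2e^{(2t^2+8t^4+8t)d}\le2e^{10td}.\qquad∎$$

**Lemma 8 (computing the potential).** For every table entry considered by the algorithm, $W_\ell(G,q;Y)$ can be computed deterministically to relative error $1/3$ in time $2^{O(d)}\operatorname{poly}(B,1/\eta)$.

*Proof.* Treat the $K$ values of $a$ separately. If $\alpha,\beta$ are independent and uniform on $[0,1]^d$, then $x=q+h(\alpha-\beta)$ has density $h^{-d}w_h(x,q)$. Parametrize $y\in Y$ by a third unit cube. Up to an explicit positive factor, the quantity to compute is $\int_{[0,1]^{3d}}e^{-Q(\omega)}d\omega$, where
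$$Q=\frac{\|y-A_q(x)\|^2}{2(h_a^2+\sigma^2)}+\frac{R_\ell(q,x-q)}h.$$
This is a quadratic polynomial with rational coefficients, nonnegative on all of $\mathbb R^{3d}$.

On the cube, $\|y-A_q(x)\|\le3hd$ and $R_\ell(q,x-q)\le h^2d^2$. Thus $Q\le6d^2/h=\operatorname{poly}(d/\eta)$. Truncating the exponential series after $O(d^2/h)$ terms therefore gives relative error at most $1/10$. So it suffices to compute the integrals of that many powers of $Q$.

We use the face recursion of Lasserre [La]. For a face $\Gamma$ of the cube, put $I_j(\Gamma)=\int_\Gamma Q^j$. Then $I_0(\Gamma)=1$, and at a vertex $I_j$ is the value of $Q^j$.

Suppose $\Gamma$ has dimension $r\ge1$. By linear algebra, find a rational minimizer $\omega^*$ of $Q$ on the affine hull of $\Gamma$, and put $Q^*=Q(\omega^*)$. On that hull, $(\omega-\omega^*)\cdot\nabla Q=2(Q-Q^*)$. The divergence theorem for the field $(\omega-\omega^*)Q^j$ gives
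$$(r+2j)I_j(\Gamma)=2jQ^*I_{j-1}(\Gamma)+\sum_{i\text{ free in }\Gamma}\Big[(1-\omega_i^*)I_j(\Gamma|_{\omega_i=1})+\omega_i^*I_j(\Gamma|_{\omega_i=0})\Big].$$
There are $3^{3d}$ faces, so dynamic programming computes all the required integrals exactly.

If $D_0$ is a common denominator of the coefficients of $Q$, then the denominator of $I_j(\Gamma)$ divides $D_0^{\,j}((2j+1)!)^{3d}$. Hence all numbers have bit length $\operatorname{poly}(B,1/\eta)$. ∎

### 3.3 Proof of Theorem 1

Estimates with relative error $1/3$ suffice for step 3, so Lemma 8 implements that step.

Initially $W_{\ell_0}\le\eta^d=\operatorname{vol}Y_*$. Hence
$$\Phi_{\ell_0}(Y_*)\le|\mathcal T_{\ell_0}(Y_*)|\le M^d(1+1/\eta)^d.$$
By Lemma 7, level $\ell$ multiplies the potential by at most $4e^{10t_\ell d}$. Since $\sum t_\ell\le1/4$, Lemma 5 gives, at every level,
$$|\mathcal T_\ell(Y_\ell)|\le K4^Ke^{8d}M^d(1+1/\eta)^d=(1/\eta)^{O(d)}.$$
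Each of the $K$ levels takes time $2^{O(d)}\operatorname{poly}(B,1/\eta)$ per entry of this table. Since $d<nm$ and $1/\eta=O(\log(2m)/\varepsilon)$, the theorem follows. ∎

## 4. A doubly logarithmic exponent

### 4.1 The algorithm

On $\Omega=[-4,4]^d\times[0,1]$, define
$$H(z,s)=(1-s)z+sF(z)=z-s\big(\pi(z)+f(\pi(z))\big).$$
Let $\delta$ be the largest power of two with $\delta\le\eta/(64(d+1)^2)$. Divide $\Omega$ into *small cubes* of side $\delta$. Each lies above a single chart box.

Inside a small cube, the first partial derivatives of each $H_i$ are bounded in absolute value by 3, and the second by 4. This follows because $f$ is multilinear with values in $[-1,1]^d$. In particular, each $H_i$ varies by at most $\eta$ on a small cube.

Use the Freudenthal–Kuhn triangulation. It splits each small cube into $(d+1)!$ simplices, one for each monotone edge path from its lowest to its highest corner. Let $\bar H$ be the piecewise affine interpolation of $H$.

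Choose $y$ uniformly from $\rho\mathbb Z^d\cap[0,\eta)^d$, where $\rho$ is a small power of two fixed below. Follow the solution path of $\bar H=y$ from $(y,0)$ by lexicographic pivoting.

We use the following standard property of this method [E, AG]. Replace $y$ by $\tilde y=y+(\alpha,\alpha^2,\dots,\alpha^d)$ for infinitesimal $\alpha>0$. Then $\bar H^{-1}(\tilde y)$ is a disjoint union of polygonal paths and cycles. It meets each simplex in at most one segment, and the paths end only on $\partial\Omega$. Passing from one simplex to the next takes one evaluation of $H$ and one pivot.

Since $\|\bar H(z,s)-z\|_\infty\le2$, there is no solution with $\|z\|_\infty=4$. There is exactly one solution with $s=0$. So our path ends in a facet with $s=1$. Any vertex $(z,1)$ of that facet has $\|F(z)-y\|_\infty\le\eta$. We output $\pi(z)$, which is correct by Lemma 3(a).

Every visited simplex $\tau$ satisfies $y\in\bar H(\tau)$. We must bound the expected number of such simplices. Following a method of Yomdin [Y], we approximate by low-degree polynomials and apply Bézout's theorem. Random rounding gives a degree that does not depend on $d$.

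### 4.2 Low-degree approximation

Define $k$ by $2^{-k}=\eta^2/8$, so $k=O(\log(1/\eta))$.

**Lemma 9.** For each chart box $X$ there is a family $\mathcal P_X$ of at most $2^d$ polynomial maps $\mathbb R^{d+1}\to\mathbb R^d$, of degree at most $k+1$, with the following property. For each interior point $\omega$ of $X\times[0,1]$, some $P\in\mathcal P_X$ satisfies
$$\|P(\omega)-H(\omega)\|\le\eta\sqrt d,\qquad\|DP(\omega)-DH(\omega)\|\le\eta\sqrt d.$$

*Proof.* Let $G$ be the chart. For $q\in\{0,1\}^d$, let $T_q$ be the Taylor polynomial of $G$ at $q$ of total degree $k$.

Fix $x\in[0,1]^d$ and let $q$ be its 1-rounding. Put $\Delta=q-x$ and $c_S=\partial_SG(x)$. Expand each monomial of $G(x')=\sum_Sc_S(x'-x)^S$ about $q$, truncate, and evaluate at $x'=x$. This gives
$$T_q(x)-G(x)=\sum_{|S|>k}c_S\Delta^S\sum_{j=0}^k(-1)^j\binom{|S|}j.$$
The inner sum has absolute value at most $2^{|S|}$, and $\mathbb E\Delta_j^2\le1/4$. By orthogonality,
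$$\mathbb E\|T_q(x)-G(x)\|^2\le\sum_{|S|>k}\|c_S\|^2.$$
Apply the same computation to each $\partial_jG$, whose Taylor polynomial of degree $k-1$ is $\partial_jT_q$. Summing and using (2),
$$\mathbb E\big[\|T_q(x)-G(x)\|^2+\|DT_q(x)-DG(x)\|^2\big]\le\sum_{|S|>k}(1+|S|)\|c_S\|^2\le4^{-k}d.$$

Some $q$ satisfies this bound. Let $F_q$ be $T_q$ expressed in the coordinates $z$. The change of coordinates enlarges derivatives by at most $8/\eta$. Hence
$$\|F_q(z)-F(z)\|^2+\|DF_q(z)-DF(z)\|^2\le\eta^2d.$$
The maps $P_q(z,s)=(1-s)z+sF_q(z)$ form the required family. ∎

For a $d\times(d+1)$ matrix $J$, put $\Lambda(J)=\det(\eta^2I+JJ^{\mathsf T})^{1/2}$.

**Lemma 10.** For every $P\in\mathcal P_X$,
$$\int_{X\times[0,1]}\mathbf 1\big[\|P\|\le3\eta\sqrt d\,\big]\,\Lambda(DP)\le2^{O(d)}k^d\eta^d.$$

*Proof.* The Cauchy–Binet formula for the matrix $[\eta I\ \ J]$ gives
$$\Lambda(J)\le\sum_{|S|=|T|}\eta^{d-|S|}\,|\det J_{S,T}|,$$
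where $S$ ranges over row sets and $T$ over column sets. There are at most $2^{2d+1}$ terms. The term with $S=T=\emptyset$ contributes at most $\eta^d$ to the integral.

Consider a term with $|S|=|T|=r\ge1$, and fix the variables outside $T$. By Bézout's theorem, each system $P_S=v$ has at most $(k+1)^r$ solutions with nonsingular Jacobian. By the area formula, the integral of $|\det(DP)_{S,T}|$ over $\{\|P\|\le3\eta\sqrt d\}$ is therefore at most $(k+1)^r$ times the volume of an $r$-dimensional ball of radius $3\eta\sqrt d$.

That volume is at most $(3\eta)^re^{\pi d}$, because $\mathbf 1[\|v\|\le\sqrt d]\le e^{\pi d-\pi\|v\|^2}$. The remaining variables range over a set of volume at most 1. So each term contributes at most $\eta^d(3(k+1))^de^{\pi d}$. ∎

### 4.3 Proof of Theorem 2

Call a small cube *relevant* if its image under $\bar H$ meets $Y_*$. Fix a relevant cube above a box $X$, and an interior point $\omega$ of the cube. Then $\|H(\omega)\|_\infty\le2\eta$. Choose $P$ by Lemma 9, so that $\|P(\omega)\|\le3\eta\sqrt d$. Put $J=DP(\omega)$.

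**The Jacobian of one simplex.** Let $\tau$ be a simplex of this cube, and let $J_\tau$ be the Jacobian of $\bar H$ on $\tau$. Each entry of $J_\tau$ is a difference quotient along an edge of the cube. It therefore differs from the corresponding entry of $DH(\omega)$ by at most $4(d+1)\delta$. Hence $E=J_\tau-J$ satisfies $\|E\|\le2\eta\sqrt d$.

Put $U=\eta^2I+JJ^{\mathsf T}$. Then $J_\tau J_\tau^{\mathsf T}\preceq2(U+EE^{\mathsf T})$. The matrix $U^{-1/2}EE^{\mathsf T}U^{-1/2}$ is positive semidefinite with trace at most $4d$. The arithmetic–geometric mean inequality gives $\det(U+EE^{\mathsf T})\le5^d\det U$. Thus
$$\det(J_\tau J_\tau^{\mathsf T})^{1/2}\le10^{d/2}\Lambda(J).$$

**The total image volume.** Since $J_\tau$ has a nontrivial kernel, $\bar H(\tau)$ is covered by the images of the $d+2$ facets of $\tau$. Each facet has $d$-dimensional volume at most $\sqrt2\,\delta^d/d!$. The map $J_\tau$ multiplies such volumes by at most $\det(J_\tau J_\tau^{\mathsf T})^{1/2}$. Summing over the $(d+1)!$ simplices of the cube gives
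$$\sum_{\tau\text{ in the cube}}\operatorname{vol}\bar H(\tau)\le2^{O(d)}\delta^d\sum_{P\in\mathcal P_X}\mathbf 1\big[\|P(\omega)\|\le3\eta\sqrt d\,\big]\,\Lambda(DP(\omega)).$$

This holds for every interior point $\omega$. Average over the cube, which has volume $\delta^{d+1}$. Then sum over the relevant cubes and apply Lemma 10 to each of the $M^d$ boxes. The result is
$$\sum_{\tau\text{ in relevant cubes}}\operatorname{vol}\bar H(\tau)\le2^{O(d)}(Mk)^d\,\eta^d/\delta. \tag{9}$$

**The expected number of pivots.** Only simplices in relevant cubes can be visited. Each set $\bar H(\tau)$ is convex and lies in a cube of side 1. Adding the $d$ coordinate segments of length $\rho$ one at a time increases its volume by at most $d2^d\rho$ in total. Therefore
$$\Pr[y\in\bar H(\tau)]\le\eta^{-d}\operatorname{vol}\big(\bar H(\tau)+[0,\rho]^d\big)\le\eta^{-d}\big(\operatorname{vol}\bar H(\tau)+d2^d\rho\big).$$

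There are $(d+1)!\,8^d\delta^{-d-1}$ simplices. We can thus choose $\rho$, with $\log(1/\rho)$ polynomial in $d$ and $\log(1/\eta)$, so that the error terms sum to at most 1. By (9), the expected number of visited simplices is at most
$$1+2^{O(d)}(Mk)^d/\delta=(\log(1/\eta))^{O(d)}/\eta.$$
Each pivot takes time $\operatorname{poly}(B,\log(1/\eta))$. This proves Theorem 2. ∎

## 5. What remains open

Our algorithms are adaptive, so they do not decide whether a fixed grid of constant size always contains an $\varepsilon$-equilibrium [BP, AB]. They also do not give an FPTAS. I do not know whether the exponent in Theorem 2 can be achieved deterministically.
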